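\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand*{\CI}{\mathcal{CI}}
\newcommand*{\CC}{\mathcal{CC}}
\newcommand*{\PP}{\mathcal{P}}
\newcommand*{\TT}{\mathcal{T}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\EE}{\mathbb{E}}
\newcommand*{\KH}{\mathbb{K}}
\newcommand*{\LH}{\mathbb{L}}
\newcommand*{\DD}{\mathsf{D}}
\newcommand*{\red}{\mathsf{r}}
\newcommand*{\bra}{\langle}
\newcommand*{\ket}{\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[The assembly map with coefficients]{On the assembly map with coefficients for complex semisimple quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
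We construct a $\gamma$-element for every complex semisimple quantum group $G_q$, and deduce that its categorical Baum-Connes assembly map is split injective with arbitrary coefficients. We identify the cokernel and show that it vanishes for all coefficients induced from the Borel subgroup. The strong Baum-Connes property holds exactly when $G$ is a product of copies of $SL(2,\C)$. We also prove the Baum-Connes conjecture with arbitrary coefficients for the duals of all $q$-deformations of simply connected compact semisimple Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

Let a second countable locally compact group $G$ act on a separable $C^*$-algebra $A$. The Baum-Connes conjecture with coefficients \cite{BCH} predicts that the $K$-theory of the reduced crossed product is computed by the assembly map
$$
\mu_A: K^{\mathsf{top}}_*(G;A) \rightarrow K_*(G \ltimes_\red A).
$$
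For connected Lie groups the basic result valid for all $A$ is due to Kasparov \cite{Kasparov}. There is an idempotent $\gamma \in KK^G(\C,\C)$ such that $\mu_A$ is an isomorphism onto the direct summand cut out by $\gamma$. For simple groups of higher rank property (T) forces $\gamma \neq 1$, and surjectivity for general $A$ is open.

The categorical formulation of the conjecture by Meyer and Nest \cite{MNtriangulated}, \cite{Meyer} makes sense for many quantum groups. Voigt \cite{Voigt} used it to define an assembly map $\mu_q^A$ for every action of a complex semisimple quantum group $G_q$, the Drinfeld double of the $q$-deformation $K_q$ of a compact form of $G$. Building on \cite{MV}, he proved that $\mu_q^A$ is bijective for $A = \C$. His proof deforms $q$ to $1$. It does not apply to general coefficients, since an action of $G_q$ does not come with a deformation to other values of $q$.

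Our main result, Theorem \ref{main}, establishes the analogue of Kasparov's theorem for all $G$ and all positive $q \neq 1$. For every separable $G_q$-$C^*$-algebra $A$ the map $\mu_q^A$ is naturally split injective, and a complement of its image is the kernel of the canonical map
$$
K_*(G_q \ltimes_\red A) \rightarrow K_*(G_q \ltimes_\red (A \boxtimes C(K_q/T))).
$$
Here $K_q/T$ is the full quantum flag manifold and $\boxtimes$ is the braided tensor product. Moreover $\mu_q^A$ is bijective whenever $A$ is induced from the Borel subgroup $B_q$. This follows from Theorem \ref{borel}, which proves the Baum-Connes conjecture with arbitrary coefficients for $B_q$ and for the discrete dual $\hat{K}_q$. Finally, $\gamma = 1$ if and only if all simple factors of $G$ have rank one, and then $\mu_q^A$ is bijective for all $A$.

We do not decide whether $\mu_q^A$ is surjective for all $A$ in higher rank. As in the classical case, what remains is the question whether $\gamma$ acts as the identity on $K_*(G_q \ltimes_\red A)$.

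The main step is the construction of a fundamental class in $KK^{K_q}(C(K_q/T),\C)$. For the dual of a classical compact group, the flag manifold was used in this way in \cite{MNcompact}. The case of $SU_q(2)$ is treated in \cite{NV}, \cite{Voigtfo}, and our statement in rank one is a short deduction from \cite{Voigtfo}. For $SU_q(3)$, Voigt and Yuncken \cite{VYflag} obtained a $G_q$-equivariant fundamental class from the Bernstein-Gelfand-Gelfand complex, and deduced the Baum-Connes conjecture for the dual of $SU_q(3)$ with trivial coefficients. As they explain, the Dirac operator of Neshveyev and Tuset \cite{NTdirac}, used in the most direct way, gives only multiples of the required class. The $T$-equivariant $KK$-theory of quantum flag manifolds was determined by Yamashita \cite{Yamashita}.

Our construction uses no differential operator. We approximate $C(K_q/T)$ by the matrix algebras $\LH(V(n\rho))$ through Berezin-Toeplitz quantization. Such approximations appear in \cite{Rieffel} for $q = 1$ and in \cite{VV} in rank one. Bhattacharjee, Giselsson and Neshveyev \cite{BGN} obtain them for $SU_q(n)$, and in general under a conjecture on Clebsch-Gordan coefficients. We need only highest weights far from the walls, and prove the required estimates for all $K$. The representations $V(n\rho)$ satisfy a linear recurrence over the representation ring. We use it to glue the matrix algebras into an extension of $C(K_q/T)$ with $KK^{K_q}$-contractible kernel. This extension plays the role of a continuous deformation in the sense of Connes and Higson \cite{CH}. Equivariance under $G_q$ is then obtained by homological arguments.

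The paper is arranged as follows. Section \ref{secprelim} fixes conventions and states the background results we use. Section \ref{sectoeplitz} contains the estimates for Toeplitz operators. In section \ref{secflag} we construct the fundamental class and determine $C(K_q/T)$ as an object of $KK^{K_q}$. The $\gamma$-element and the assembly maps are the subject of section \ref{secbc}.

As for notation, $\LH$ and $\KH$ stand for adjointable and compact operators, $[X]$ is the closed linear span of $X$, and tensor products of $C^*$-algebras are minimal. Subscripts indicate legs. A vector $v \in V$ is also viewed as a map $\C \rightarrow V$. Objects of Kasparov categories are separable, morphisms are composed from right to left, and $\bra X \ket$ is the localising subcategory generated by $X$.

\section{Preliminaries} \label{secprelim}

Our general references are \cite{VYbook} for complex quantum groups and \cite{NV}, \cite{Voigt} for their actions.

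Let $G$ be a simply connected complex semisimple Lie group with compact form $K$, maximal torus $T \subset K$ and Weyl group $W$, and put $m = |W|$. We write $\mathbf{P}$ for the weights, $\mathbf{P}^+$ for the dominant weights, $\mathbf{Q}^+$ for the monoid generated by the simple roots $\alpha_i$, and $\rho$ for the half-sum of the positive roots. Short roots have $(\alpha,\alpha) = 2$. Since $K_q \cong K_{1/q}$, \emph{we assume $q > 1$ throughout.}

We use generators $E_i, F_i = E_i^*$ and $K_i^{\pm 1}$ of $U_q(\mathfrak{g})$ such that $K_i$ acts on vectors of weight $\nu$ by $q^{(\alpha_i,\nu)/2}$ and
$$
[E_i,F_j] = \delta_{ij} \frac{K_i^2 - K_i^{-2}}{q_i - q_i^{-1}}, \qquad q_i = q^{(\alpha_i,\alpha_i)/2}.
$$
On a tensor product $E_i$ acts by $E_i \otimes K_i + K_i^{-1} \otimes E_i$. A \emph{representation} of $K_q$ will mean a finite dimensional unitary weight module $V$. It determines a unitary $u^V \in C(K_q) \otimes \LH(V)$, and
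$$
(\Delta \otimes \id)(u^V) = u^V_{13} u^V_{23}, \qquad u^{V \otimes V'} = u^V_{12} u^{V'}_{13}.
$$
The coefficients $u^V_{\eta,v} = (1 \otimes \eta^*) u^V (1 \otimes v)$ span the Hopf $*$-algebra $\mathcal{O}(K_q)$, whose counit $\epsilon$ extends to $C(K_q)$. For $\lambda \in \mathbf{P}^+$ let $V(\lambda)$ be the irreducible representation with highest weight unit vector $\xi_\lambda$, and put $u^\lambda = u^{V(\lambda)}$. We write $\lambda \to \infty$ if $(\lambda,\alpha_i) \to \infty$ for every $i$.

Let $h$ be the Haar state. For a linear map $t: V' \rightarrow V$ put
$$
\EE(t) = (h \otimes \id)(u^V (1 \otimes t) (u^{V'})^*).
$$
Then $\EE$ is a contractive projection onto the intertwiners, and it commutes with composition by intertwiners on either side. By the Schur orthogonality relations and the quantum dimension formula, $\EE(\xi_\lambda \xi_\lambda^*)$ is the scalar
\begin{equation} \label{clambda}
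c_\lambda = \frac{q^{(2\rho,\lambda)}}{\dim_q V(\lambda)} = \prod_{\alpha > 0} \frac{1 - q^{-2(\rho,\alpha)}}{1 - q^{-2(\lambda + \rho,\alpha)}}.
\end{equation}
In particular $c_\lambda$ converges to a number $c > 0$ as $\lambda \to \infty$.

Actions of $K_q$ are left coactions $\alpha: A \rightarrow C(K_q) \otimes A$. We equip $A \otimes \LH(V)$ with the coaction $x \mapsto (u^V_{13})^* (\alpha \otimes \id)(x) u^V_{13}$, which makes it equivariantly Morita equivalent to $A$. With this convention $\LH(V) \otimes \LH(V') = \LH(V \otimes V')$ equivariantly, and the map $x \mapsto 1 \otimes x$ from $\LH(V')$ to $\LH(V \otimes V')$ is equivariant. The Cartan involution combined with the unitary antipode $R$ gives an automorphism of $C(K_q)$ which reverses $\Delta$ and preserves $T$. Hence every statement about left actions has a mirror image for right actions.

The quantum flag manifold is the $K_q$-$C^*$-algebra
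$$
Z = C(K_q/T) = \ind_T^{K_q}(\C) = [u^V_{\eta,v} \mid v \text{ of weight } 0].
$$
By the work of Soibelman, see \cite{SD}, \cite{NThom}, it is of type I with exactly $m$ classes of irreducible representations.

We identify the representation ring of $K_q$ with $R(K) = R(T)^W$. The Weyl character map
$$
\chi: R(T) \rightarrow R(K), \qquad \chi(x) = \frac{\sum_{w} \det(w)\, w(x e^\rho)}{\sum_w \det(w)\, e^{w\rho}}
$$
is $R(K)$-linear and sends $e^\lambda$ to $[V(\lambda)]$ for $\lambda \in \mathbf{P}^+$. There are $R(K)$-bases $x_1 = 1, x_2, \dots, x_m$ and $y_1, \dots, y_m$ of $R(T)$ such that
\begin{equation} \label{dualbases}
\chi(y_i x_j) = \delta_{ij},
\end{equation}
see \cite{Steinberg} and \cite[1.6]{KL}.

An action of $\hat{K}_q$ is a coaction $\hat{\alpha}: A \rightarrow M(C^*(K_q) \otimes A)$. Viewing $g \in \mathcal{O}(K_q)$ as a functional on $C^*(K_q) = \bigoplus_\lambda \LH(V(\lambda))$, we write $g \cdot a = (g \otimes \id)\hat{\alpha}(a)$. Then $\hat{K}_q$ also acts on $C(K_q) \otimes A$ by
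\begin{equation} \label{adjoint}
g \cdot (f \otimes a) = g_{(1)} f S(g_{(3)}) \otimes g_{(2)} \cdot a.
\end{equation}
An action of $G_q = K_q \bowtie \hat{K}_q$ is a pair $(\alpha, \hat{\alpha})$ satisfying the Yetter-Drinfeld condition $\alpha(g \cdot a) = g \cdot \alpha(a)$, see \cite[section 3]{NV}. An example is $Q = C_0(G_q/K_q)$. This is $C^*(K_q)$ with the above action of $K_q$ on each block and with $\hat{\alpha} = \hat{\Delta}$. The characteristic function of $K_q$ is the unit $p \in Q$ of the block $\lambda = 0$.

The Borel subgroup is the closed quantum subgroup $B_q = T \bowtie \hat{K}_q$ of $G_q$. Each $t \in T$ defines a group-like unitary in $M(C^*(K_q))$, and an action of $B_q$ consists of $\hat{\alpha}$ and an action $\theta$ of $T$ with
\begin{equation} \label{borelaction}
\hat{\alpha}\, \theta_t = (\Ad(t) \otimes \theta_t)\, \hat{\alpha}.
\end{equation}
Let $\kappa_t$ be the conjugation automorphism of $C(K_q)$, given by $(\kappa_t \otimes \id)(u^V) = (1 \otimes t^{-1}) u^V (1 \otimes t)$, and let $C_t$ be the induced unitary on $L^2(K_q)$. Unitary representations of $B_q$ are the covariant representations of $(C(K_q), \kappa)$. Moreover $B_q \ltimes_\red A = T \ltimes (\hat{K}_q \ltimes_\red A)$, where $T$ acts by $\kappa$ on $C(K_q)$ and by $\theta$ on $A$.

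If $\hat{K}_q$ acts on $A$ and $K_q$ acts on $Y$, their braided tensor product is the $C^*$-algebra
$$
A \boxtimes Y = [\hat{\alpha}(A)_{12}\, \alpha(Y)_{13}] \subset \LH(L^2(K_q) \otimes A \otimes Y),
$$
see \cite{NV}, \cite{MRW}. If $A$ is a $G_q$-$C^*$-algebra then $K_q$ acts on $A \boxtimes Y$, and if both factors are $G_q$-$C^*$-algebras then $G_q$ does. In either case the maps from $A$ and $Y$ to $M(A \boxtimes Y)$ are equivariant.

All quantum groups that occur here are algebraic, hence strongly regular. We use the following facts about their Kasparov categories, see \cite{BS}, \cite[section 4]{NV} and \cite[section 4]{Voigt}. An extension with an equivariant completely positive contractive section gives an exact triangle. By the universal property, a functor between categories of actions descends to the Kasparov categories if it preserves homotopies, split extensions, and inclusions of full corners cut out by invariant projections. The functors used below also preserve suspensions, mapping cones and countable direct sums, so they send $\bra X \ket$ into the localising subcategory generated by the image of $X$. The product $\boxtimes$ makes $KK^{G_q}$ a monoidal category with unit $\C$. Finally, there is a natural isomorphism
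\begin{equation} \label{frobenius}
KK^{K_q}(A, \ind_T^{K_q}(Y)) \cong KK^T(A,Y),
\end{equation}
given by restriction to $T$ followed by $\epsilon \otimes \id$.

Let $(H,H_0)$ be one of the pairs $(G_q,K_q)$, $(B_q,T)$ or $(\hat{K}_q,\{1\})$, so that $H_0$ is compact and open in $H$. Let $\CI_H \subset KK^H$ consist of the objects isomorphic to actions induced from $H_0$, and let $\CC_H$ consist of those which become zero in $KK^{H_0}$. By \cite[Theorem 4.8 and the proof of Proposition 5.1]{Voigt} the pair $(\bra \CI_H \ket, \CC_H)$ is complementary. Thus every $A$ has a cellular approximation $L(A) \rightarrow A$, that is, a morphism with source in $\bra \CI_H \ket$ and cone in $\CC_H$. It is unique up to isomorphism, and every morphism from an object of $\bra \CI_H \ket$ to $A$ factors through it. The assembly map is the induced map
$$
K_*(H \ltimes_\red L(A)) \rightarrow K_*(H \ltimes_\red A).
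$$
For $H = \hat{K}_q$ this is the assembly map of \cite{Meyer}. For $H = G_q$ we denote it by $\mu_q^A$, omit the subscript $H$, and write $\DD: \PP \rightarrow \C$ for the cellular approximation of $\C$.

\section{Toeplitz operators on quantum flag manifolds} \label{sectoeplitz}

The aim of this section is to show that $\LH(V(\lambda))$ approximates $Z$ as $\lambda \to \infty$, compatibly with tensor products. By equivariance, all estimates reduce to weight spaces at a fixed distance from the highest weight.

Put $e_i = (q_i - q_i^{-1})^{1/2} K_i^{-1} E_i$ and $f_i = e_i^*$. The defining relations give
\begin{equation} \label{boson}
e_i f_j - q^{(\alpha_i,\alpha_j)} f_j e_i = \delta_{ij}(1 - K_i^{-4}),
\end{equation}
and on a tensor product $e_i$ and $f_i$ act by
\begin{equation} \label{coproduct}
e_i \otimes 1 + K_i^{-2} \otimes e_i, \qquad f_i \otimes 1 + K_i^{-2} \otimes f_i.
\end{equation}
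For fixed $\beta \in \mathbf{Q}^+$, the operator $K_i^{-1}$ tends to zero on the weight space $V(\lambda)_{\lambda - \beta}$ as $\lambda \to \infty$. In the limit, \eqref{boson} becomes the $q$-boson relation of Kashiwara \cite{Kashiwara}.

The elements $f_i$ satisfy the quantum Serre relations and generate the negative part $U^-$ of $U_q(\mathfrak{g})$. Let $U^-_\beta$ be its component of weight $-\beta$.

\begin{lemma} \label{limitform}
For $y, y' \in U^-$ the limit $\bra y, y' \ket = \lim_{\lambda \to \infty} \bra y \xi_\lambda, y' \xi_\lambda \ket$ exists, and it defines a positive definite inner product on $U^-$.
\end{lemma}

\proof Let $\partial_i$ be the skew derivation of $U^-$ given by $\partial_i(1) = 0$ and $\partial_i(f_j y) = \delta_{ij} y + q^{(\alpha_i,\alpha_j)} f_j \partial_i(y)$. If $y'$ is a monomial then \eqref{boson} yields
$$
e_i y' \xi_\lambda = (\partial_i(y') + q^{-2(\alpha_i,\lambda)} y'') \xi_\lambda
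$$
with $y'' \in U^-$ independent of $\lambda$. By induction on the length of monomials the limit exists, and it satisfies $\bra 1,1 \ket = 1$ and $\bra f_i y, y' \ket = \bra y, \partial_i(y') \ket$. On the real span of the monomials this is the recursion for the Drinfeld pairing, up to a nonzero factor on each weight space. That pairing is nondegenerate since $q$ is not a root of unity \cite[chapter 6 and 8.30]{Jantzen}. Our form is a limit of positive semidefinite forms, so it is positive definite. \qed

For fixed $\beta$ and large $\lambda$ we may therefore identify $U^-_\beta$ with $V(\lambda)_{\lambda - \beta}$ by $y \mapsto y\xi_\lambda$. Under these identifications the inner products converge, $f_i$ is left multiplication, and $e_i$ converges to $\partial_i$. The common kernel of the $\partial_i$ is the orthogonal complement of $\sum_i f_i U^-$, which is $\C 1$.

Let $v$ be a vector of weight $\nu$ in a representation $V$, and assume that $\lambda + \nu$ is dominant. The component of $\xi_\lambda \otimes v$ in the $(\lambda + \nu)$-isotypical part of $V(\lambda) \otimes V$ is a highest weight vector or zero. Let
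$$
s^v_\lambda: V(\lambda + \nu) \rightarrow V(\lambda) \otimes V
$$
be the intertwiner sending $\xi_{\lambda + \nu}$ to this component. The norm of an intertwiner with irreducible source can be computed on any unit vector. In particular $\|s^v_\lambda\| \leq \|v\|$.

\begin{lemma} \label{asymptotics}
For every $y \in U^-$ we have $\|s^v_\lambda(y \xi_{\lambda + \nu}) - y\xi_\lambda \otimes v\| \to 0$ as $\lambda \to \infty$. If $\nu = 0$ and $\beta$ is fixed, then $\|s^v_\lambda \zeta - \zeta \otimes v\| \to 0$ uniformly for $\zeta$ in the unit ball of $V(\lambda)_{\lambda - \beta}$.
\end{lemma}

\proof For large $\lambda$ identify the weight space $(V(\lambda) \otimes V)_{\lambda + \nu}$ with the fixed finite dimensional space $\bigoplus_\beta U^-_\beta \otimes V_{\nu + \beta}$, and do the same for the weights $\lambda + \nu + \alpha_i$. By \eqref{coproduct} the operators $e_i$ on this space converge to $\partial_i \otimes 1$, whose common kernel is $1 \otimes V_\nu$.

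Let $M_\lambda$ be the common kernel of the $e_i$. Its dimension is the multiplicity of $V(\lambda + \nu)$ in $V(\lambda) \otimes V$, which equals $\dim V_\nu$ for large $\lambda$ by the Weyl character formula. Any limit point of the spaces $M_\lambda$ in the Grassmannian lies in $1 \otimes V_\nu$ and has the same dimension. Hence $M_\lambda \to 1 \otimes V_\nu$. Since the inner products converge, so do the orthogonal projections onto these spaces. This is the claim for $y = 1$.

Suppose the claim holds for a monomial $y$, and apply $f_i$ to the difference. On the weight space in question, the first summand of $f_i \otimes 1 + K_i^{-2} \otimes f_i$ is uniformly bounded and the second tends to zero. So the claim holds for $f_i y$. The last assertion follows from Lemma \ref{limitform} by choosing a basis of $U^-_\beta$. \qed

We define the Toeplitz map $\tau_\lambda: Z \rightarrow \LH(V(\lambda))$ by
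\begin{equation} \label{deftau}
\tau_\lambda(f) = c_\lambda^{-1} (h \otimes \id)(u^\lambda (f \otimes \xi_\lambda \xi_\lambda^*) (u^\lambda)^*).
\end{equation}
It is unital and completely positive. Apply $\Delta \otimes \id$ to $u^\lambda (f \otimes \xi_\lambda \xi_\lambda^*) (u^\lambda)^*$, and then $h$ in the second leg. This gives
$$
1 \otimes \tau_\lambda(f) = u^\lambda\, (\id \otimes \tau_\lambda)\Delta(f)\, (u^\lambda)^*,
$$
so $\tau_\lambda$ is $K_q$-equivariant. If $v$ has weight zero then $\xi_\lambda \otimes v - s^v_\lambda \xi_\lambda$ has no $\lambda$-isotypical component, and therefore
\begin{equation} \label{tauformula}
\tau_\lambda(u^V_{\eta,v}) = c_\lambda^{-1} (1 \otimes \eta^*)\, \EE((\xi_\lambda \otimes v)\xi_\lambda^*) = (1 \otimes \eta^*) s^v_\lambda.
\end{equation}
For an arbitrary representation $U$ let $\tau_U(f) \in \LH(U)$ act by $\tau_\lambda(f)$ on every copy of $V(\lambda)$. These operators commute with all intertwiners.

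\begin{prop} \label{toeplitz}
Let $f, f' \in Z$. As $\lambda \to \infty$ the following holds.
\begin{itemize}
\item[a)] $\|\tau_\lambda(ff') - \tau_\lambda(f)\tau_\lambda(f')\| \to 0$ and $\bra \xi_\lambda, \tau_\lambda(f) \xi_\lambda \ket \to \epsilon(f)$.
\item[b)] $\|\tau_{X \otimes V(\lambda)}(f) - 1 \otimes \tau_\lambda(f)\| \to 0$ for every representation $X$.
\item[c)] Let $v \in V$ be a unit vector of weight $\nu$, and let
$$
p_v = u^V(1 \otimes vv^*)(u^V)^* \in Z \otimes \LH(V).
$$
For large $\lambda$ there are projections $r_\lambda$ onto subrepresentations of $V(\lambda) \otimes V$ isomorphic to $V(\lambda + \nu)$ such that $\|(\tau_\lambda \otimes \id)(p_v) - r_\lambda\| \to 0$.
\end{itemize}
\end{prop}

\proof The Toeplitz maps are contractive, so in a) and b) we may take $f = u^V_{\eta,v}$ and $f' = u^{V'}_{\eta',v'}$ with $v, v'$ of weight zero.

a) We have $ff' = u^{V \otimes V'}_{\eta \otimes \eta', v \otimes v'}$, and \eqref{tauformula} gives
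$$
\tau_\lambda(ff') - \tau_\lambda(f)\tau_\lambda(f') = (1 \otimes \eta \otimes \eta')^* \bigl(s_\lambda^{v \otimes v'} - (s^v_\lambda \otimes 1)s^{v'}_\lambda\bigr).
$$
By Lemma \ref{asymptotics}, both intertwiners in the bracket send $\xi_\lambda$ to $\xi_\lambda \otimes v \otimes v' + o(1)$. Hence their difference tends to zero in norm. Similarly, $\bra \xi_\lambda \otimes \eta, s^v_\lambda \xi_\lambda \ket \to \bra \eta, v \ket = \epsilon(f)$.

b) The representation $X \otimes V(\lambda)$ is a sum of at most $\dim X$ irreducibles $V(\lambda + \nu)$, where $\nu$ is a weight of $X$. Let $j: V(\lambda + \nu) \rightarrow X \otimes V(\lambda)$ be an isometric intertwiner. The unit vector $j \xi_{\lambda + \nu}$ lies in $\bigoplus_\beta X_{\nu + \beta} \otimes V(\lambda)_{\lambda - \beta}$, with $\beta$ in a fixed finite set. By Lemma \ref{asymptotics}, both $(1 \otimes s^v_\lambda) j$ and $(j \otimes 1) s^v_{\lambda + \nu}$ send $\xi_{\lambda + \nu}$ to $j\xi_{\lambda + \nu} \otimes v + o(1)$, uniformly in $j$. Thus these intertwiners agree asymptotically, and
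$$
(1 \otimes \tau_\lambda(f)) j = j\, \tau_{\lambda + \nu}(f) + o(1) = \tau_{X \otimes V(\lambda)}(f) j + o(1).
$$
Summing over the irreducible components proves b).

c) For large $\lambda$ let $s$ be the isometry $s^v_\lambda/\|s^v_\lambda\|$ and put $r_\lambda = ss^*$. Lemma \ref{asymptotics} gives $\xi_\lambda \otimes v = s\xi_{\lambda + \nu} + o(1)$. Since $\EE$ is contractive and $c_\lambda \to c > 0$, we get
$$
(\tau_\lambda \otimes \id)(p_v) = c_\lambda^{-1} \EE((\xi_\lambda \otimes v)(\xi_\lambda \otimes v)^*) = c_\lambda^{-1} c_{\lambda + \nu}\, ss^* + o(1) = r_\lambda + o(1).
$$
This finishes the proof. \qed

\section{Equivariant Kasparov theory of quantum flag manifolds} \label{secflag}

We now turn the Toeplitz maps into a $K$-homology class. By \eqref{frobenius} we identify $KK^{K_q}(\C,Z)$ with $R(T)$. The unit map $\iota: \C \rightarrow Z$ corresponds to $1$, and composition with $\ind_T^{K_q}(y) \in KK^{K_q}(Z,Z)$ is multiplication by $y \in R(T)$. The projection $p_v$ in Proposition \ref{toeplitz} is invariant and $(\epsilon \otimes \id)(p_v) = vv^*$, so its class is $e^\nu$.

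\begin{theorem} \label{fundamental}
There is a class $\delta \in KK^{K_q}(Z,\C)$ such that $\delta \circ x = \chi(x)$ for all $x \in R(T)$.
\end{theorem}

\proof Define $a_0 = 1, a_1, \dots, a_m \in R(K)$ by
$$
\prod_{w \in W} (1 - e^{w\rho} t) = \sum_{j = 0}^m a_j t^j.
$$
This polynomial vanishes at $t = e^\rho$ because $-\rho \in W\rho$. Hence
\begin{equation} \label{recurrence}
\sum_{j = 0}^m a_j\, \chi(e^{(n + j)\rho + \nu}) = 0
\end{equation}
for all $n$ and all $\nu \in \mathbf{P}$. Choose representations $X^0_j, X^1_j$ with $a_j = [X_j^0] - [X_j^1]$, and abbreviate $V_n = V(n\rho)$. For $n \geq 0$, equation \eqref{recurrence} with $\nu = 0$ shows that
$$
\bigoplus_{j} X^0_j \otimes V_{n + j} \cong \bigoplus_{j} X^1_j \otimes V_{n + j}.
$$
We identify the two sides by a unitary intertwiner and call the result $U_n$. For a sequence of operators $b_n \in \LH(V_n)$ and $k = 0,1$, let $\sigma_n^k(b) \in \LH(U_n)$ be the operator $\bigoplus_j 1 \otimes b_{n + j}$ on $\bigoplus_j X^k_j \otimes V_{n + j}$. The maps $\sigma_n^k$ are equivariant unital $*$-homomorphisms.

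For $l \geq 0$ let $\TT_l$ be the set of triples $(f,(b_n)_{n \geq l},(d_n)_{n \geq l})$ with $f \in Z$, $b_n \in \LH(V_n)$ and $d_n \in C([0,1],\LH(U_n))$ such that
\begin{gather*}
d_n(0) = \sigma_n^0(b), \qquad d_n(1) = \sigma_n^1(b), \\
\|b_n - \tau_{V_n}(f)\| \to 0, \qquad \sup_t \|d_n(t) - \tau_{U_n}(f)\| \to 0.
\end{gather*}
The highest weights in $U_n$ stay at bounded distance from $n\rho$. So Proposition \ref{toeplitz} a) shows that $\TT_l$ is a $C^*$-algebra under componentwise operations. Let $\pi_l: \TT_l \rightarrow Z$ be the first projection and $J_l$ its kernel. By Proposition \ref{toeplitz} b), the formulas
$$
b_n = \tau_{V_n}(f), \qquad d_n(t) = (1 - t)\sigma_n^0(b) + t \sigma_n^1(b)
$$
define a unital completely positive section $\Lambda_l$ of $\pi_l$. The componentwise coactions define an action of $K_q$ on $J_l$, and $\Lambda_l$ is equivariant in each component. Hence $\TT_l = J_l + \Lambda_l(Z)$ is a separable $K_q$-$C^*$-algebra.

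We claim that $J_l \cong 0$ in $KK^{K_q}$. The extension
$$
0 \rightarrow \bigoplus_{n \geq l} C_0((0,1),\LH(U_n)) \rightarrow J_l \rightarrow \bigoplus_{n \geq l} \LH(V_n) \rightarrow 0
$$
has an equivariant completely positive contractive section, again by linear interpolation. Therefore $J_l \in \bra \C \ket$. The functor $KK_*^{K_q}(\C,-)$ commutes with direct sums by the Green-Julg theorem. Up to sign, the boundary map of the extension for this functor is $\sigma^0_* - \sigma^1_*$, that is,
$$
\bigoplus_{n \geq l} R(K) \rightarrow \bigoplus_{n \geq l} R(K), \qquad (z_n) \mapsto (z_n + a_1 z_{n + 1} + \cdots + a_m z_{n + m}).
$$
On finitely supported sequences this is the identity plus a locally nilpotent map, so it is bijective. The two other groups of the ideal and the quotient in the six-term sequence vanish. Thus $KK_*^{K_q}(\C,J_l) = 0$. As $J_l \in \bra \C \ket$, this implies $KK^{K_q}(J_l,J_l) = 0$, which proves the claim.

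Consequently $\pi_l$ is invertible in $KK^{K_q}$. For $n \geq l$ let $\delta_n \in KK^{K_q}(Z,\C)$ be the composite of $\pi_l^{-1}$, the evaluation $\TT_l \rightarrow \LH(V_n)$, and the Morita equivalence between $\LH(V_n)$ and $\C$. The truncation maps $\TT_0 \rightarrow \TT_l$ show that $\delta_n$ does not depend on $l$. On $\TT_0$ the homomorphisms $\sigma_n^0$ and $\sigma^1_n$ are equivariantly homotopic through the component $d_n$. Hence
\begin{equation} \label{recurrence2}
\sum_{j = 0}^m a_j\, (\delta_{n + j} \circ e^\nu) = 0
\end{equation}
in $R(K)$ for all $n \geq 0$ and $\nu \in \mathbf{P}$.

Now fix $\nu$, and choose a unit vector $v$ of weight $\nu$ in some representation $V$. The element $g_l = (\Lambda_l \otimes \id)(p_v)$ of $\TT_l \otimes \LH(V)$ is self-adjoint and invariant. Since $g_0^2 - g_0 \in J_0 \otimes \LH(V)$, we have $\|g_l^2 - g_l\| \to 0$. For large $l$, functional calculus therefore gives an invariant projection which lifts $p_v$ and has distance $o(1)$ from $g_l$. By Proposition \ref{toeplitz} c), its component in $\LH(V_l \otimes V)$ is eventually at distance less than $1$ from $r_{l\rho}$, and hence equivariantly equivalent to it. We conclude that
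$$
\delta_l \circ e^\nu = [V(l\rho + \nu)] = \chi(e^{l\rho + \nu})
$$
for all large $l$. Since $a_0 = 1$, descending induction using \eqref{recurrence} and \eqref{recurrence2} gives $\delta_l \circ e^\nu = \chi(e^{l\rho + \nu})$ for all $l \geq 0$. So $\delta = \delta_0$ has the required property. \qed

\begin{theorem} \label{flag}
The morphism $\phi = (x_1, \dots, x_m): \C^m \rightarrow Z$ is invertible in $KK^{K_q}$.
\end{theorem}

\proof Let $\psi: Z \rightarrow \C^m$ have the components $\delta \circ \ind_T^{K_q}(y_i)$. By Theorem \ref{fundamental} and \eqref{dualbases} we have $\psi \phi = \id$. Thus $Z \cong \C^m \oplus C$, where $C$ is the cone of $\phi$.

We first show that $C \cong 0$ in $KK^T$. The algebra $Z$ has a composition series with $m$ subquotients, each an algebra of compact operators. The divisible group $T$ acts trivially on the finite spectrum of $Z$, so all ideals are $T$-invariant. Projective representations of a torus lift, so each subquotient is $T$-equivariantly Morita equivalent to $\C$. The extensions involved have equivariant completely positive contractive sections, by nuclearity and averaging. It follows that $Z \in \bra \C \ket$ in $KK^T$, that $K_1^T(Z) = 0$, and that $K_0^T(Z) \cong R(T)^m$. A surjective endomorphism of $R(T)^m$ is bijective, so $\psi$ induces an isomorphism on $K^T_*$. Hence $C$ is an object of $\bra \C \ket \subset KK^T$ with $K_*^T(C) = 0$, and it vanishes in $KK^T$.

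Now \eqref{frobenius} gives $KK^{K_q}(C,Z) \cong KK^T(C,\C) = 0$. Since $C$ is a direct summand of $Z$, it is zero in $KK^{K_q}$. \qed

\begin{cor} \label{regular}
Let $K_q \times T$ act on $C(K_q)$ by left and right translations. Then $C(K_q) \in \bra \C \ket$ in $KK^{K_q \times T}$.
\end{cor}

\proof We have $C(K_q) = \ind_{T \times T}^{K_q \times T}(C(T))$. The algebra $C(T)$ is a tensor product of copies of $C(S^1)$, on each of which $T \times T$ acts by rotations through a character. The algebra of the closed disc is equivariantly homotopy equivalent to $\C$, and that of the open disc is isomorphic to $\C$ in $KK^{T \times T}$ by Bott periodicity. So each $C(S^1)$, and hence $C(T)$, lies in $\bra \C \ket \subset KK^{T \times T}$. Inducing, we get $C(K_q) \in \bra Z \ket$, where the factor $T$ acts trivially on $Z$. Now inflate Theorem \ref{flag} to $K_q \times T$. \qed

\section{The assembly map with coefficients} \label{secbc}

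It remains to pass from $K_q$ to $G_q$. We begin with a criterion for an action to be compactly induced.

\begin{lemma} \label{recognition}
Let $A$ be a $G_q$-$C^*$-algebra with an equivariant nondegenerate $*$-homomorphism $Q \rightarrow M(A)$ under which $p$ becomes central. Then $A \cong \ind_{K_q}^{G_q}(pA)$ in $KK^{G_q}$.
\end{lemma}

\proof By \cite[section 2]{Voigt}, for every $K_q$-$C^*$-algebra $Y$ the projection $p$ is full in $G_q \ltimes_\red \ind_{K_q}^{G_q}(Y)$, with corner $K_q \ltimes Y$. In particular, $p$ is full in $G_q \ltimes_\red Q$, with corner $C^*(K_q)p$. The nondegenerate homomorphism $G_q \ltimes_\red Q \rightarrow M(G_q \ltimes_\red A)$ shows that $p$ is full in $G_q \ltimes_\red A$. Since $p$ commutes with $A$, the corner is
$$
p(G_q \ltimes_\red A)p = [p\, C^*_\red(G_q)\, p A] = [C^*(K_q)\, pA] = K_q \ltimes pA.
$$
The dual coaction fixes $p$ and $pA$, and is given by the coproduct on $C^*(K_q) \subset C^*_\red(G_q)$. The same description applies to the corner for $\ind_{K_q}^{G_q}(pA)$. So the two reduced crossed products are Morita equivalent, equivariantly for the dual coactions. Baaj-Skandalis duality \cite[Theorem 4.3]{Voigt} gives the assertion. \qed

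The next lemma is a version of an observation at the end of \cite{Voigt}. We include a proof because the order of the factors matters.

\begin{lemma} \label{ideal}
For every $G_q$-$C^*$-algebra $A$ the functor $A \boxtimes -$ preserves $\bra \CI \ket$ and $\CC$. In particular, $\id \boxtimes \DD: A \boxtimes \PP \rightarrow A$ is a cellular approximation.
\end{lemma}

\proof The functor $A \boxtimes -$ is also defined on $KK^{K_q}$ and commutes with restriction, so it preserves $\CC$. An induced algebra $A' = \ind_{K_q}^{G_q}(Y) \subset M(C_0(G_q) \otimes Y)$ satisfies the hypothesis of Lemma \ref{recognition}. So does $A \boxtimes A'$, through the map $M(A') \rightarrow M(A \boxtimes A')$. Indeed, $\alpha(p)_{13} = 1 \otimes 1 \otimes p$ commutes with $\hat{\alpha}(A)_{12}$. Thus $A \boxtimes -$ preserves $\CI$, and hence $\bra \CI \ket$. \qed

For a $B_q$-$C^*$-algebra $A$ put $I(A) = \ind_T^{K_q}(A) \subset C(K_q) \otimes A$. The action \eqref{adjoint} and the coaction $\Delta \otimes \id$ satisfy the Yetter-Drinfeld condition, and by \eqref{borelaction} they preserve $I(A)$. We obtain a functor $I: KK^{B_q} \rightarrow KK^{G_q}$, which becomes $\ind_T^{K_q}$ after restriction to $K_q$. In particular $Z = I(\C)$ is a $G_q$-$C^*$-algebra, with the usual adjoint action of $\hat{K}_q$, and $\iota$ is $G_q$-equivariant.

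The following proof uses a partial form of Baaj-Skandalis duality, of the kind considered in \cite[Proposition 5.5]{Voigt} and \cite{Kitamura}.

\begin{prop} \label{cellular}
We have $Z \in \bra \ind_{K_q}^{G_q}(Z) \ket$ in $KK^{G_q}$. In particular $Z \in \bra \CI \ket$.
\end{prop}

\proof Let $Y$ carry a \emph{right} action of $K_q$ and a commuting action $\sigma$ of $T$. The crossed product $\Theta(Y) = Y \rtimes K_q = [Y\, C^*(K_q)]$ has a dual action of $\hat{K}_q$, given by $\hat{\alpha}(yx) = (1 \otimes y)\hat{\Delta}(x)$. Extend $\sigma_t$ to $\Theta(Y)$ by the identity on $C^*(K_q)$, and put $\theta_t = \Ad(t) \circ \sigma_t$. Since $\hat{\alpha}(t) = t \otimes t$, condition \eqref{borelaction} holds. In this way $\Theta$ defines a functor from the Kasparov category of such algebras $Y$ to $KK^{B_q}$. By construction, $\Theta(\C)$ is the restriction of $Q$ to $B_q$.

Now let $Y = C(K_q)$, with $K_q$ acting by right and $T$ by left translations. Then $\Theta(Y) = \KH(L^2(K_q))$, and $\theta_t$ is implemented by $C_t$. As in Takesaki-Takai duality, the dual action is implemented by the representation $\pi(g) = J R(g)^* J$ of $C(K_q)$, where $J$ is the modular conjugation of $h$. Since $\kappa_t$ is an automorphism of the quantum group $K_q$, it commutes with $R$, and $C_t$ commutes with $J$. Hence $C_t \pi(g) C_t^* = \pi(\kappa_t(g))$. So the action on $\Theta(Y)$ is implemented by a unitary representation of $B_q$, and $\Theta(Y) \cong \C$ in $KK^{B_q}$.

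Applying $\Theta$ to the mirror image of Corollary \ref{regular} gives $\C \in \bra Q \ket$ in $KK^{B_q}$. Applying $I$ gives $Z \in \bra I(Q) \ket$ in $KK^{G_q}$. Finally, the coaction $\alpha: Q \rightarrow I(Q) \subset C(K_q) \otimes Q$ is nondegenerate, and it is $G_q$-equivariant by the Yetter-Drinfeld condition. It sends $p$ to the central projection $1 \otimes p$, and $(1 \otimes p)I(Q) = Z$. Lemma \ref{recognition} shows that $I(Q) \cong \ind_{K_q}^{G_q}(Z)$. \qed

\begin{theorem} \label{dualdirac}
There is an isomorphism $\PP^{\oplus m} \cong C(K_q/T)$ in $KK^{G_q}$. Moreover, there is a morphism $\eta \in KK^{G_q}(\C,\PP)$ which factors through $\iota: \C \rightarrow C(K_q/T)$ and satisfies $\eta \circ \DD = \id_\PP$.
\end{theorem}

\proof Letting $\hat{K}_q$ act trivially on representations of $T$, we view $x_i$ as an element of $KK^{B_q}(\C,\C)$. Let $\Phi: \PP^{\oplus m} \rightarrow Z$ have the components $I(x_i) \circ \iota \circ \DD$. Its restriction to $K_q$ is $\phi \circ \DD^{\oplus m}$, which is invertible by Theorem \ref{flag}. So the cone of $\Phi$ lies in $\CC$. By Proposition \ref{cellular} it also lies in $\bra \CI \ket$. Hence it is zero, and $\Phi$ is invertible.

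Let $\eta$ be the first component of $\Phi^{-1} \circ \iota$. Since $x_1 = 1$, the first component of $\Phi$ is $\iota \circ \DD$, and therefore $\eta \circ \DD = \id$. \qed

We call $\eta$ the dual Dirac morphism, and the idempotent $\gamma = \DD \circ \eta \in KK^{G_q}(\C,\C)$ the $\gamma$-element of $G_q$. Before drawing consequences for $G_q$ we treat its amenable subgroups $\hat{K}_q$ and $B_q$.

\begin{theorem} \label{borel}
The quantum groups $H = \hat{K}_q$ and $H = B_q$ satisfy the Baum-Connes conjecture with arbitrary coefficients. More precisely, for every $H$-$C^*$-algebra $A$ the morphism $H \ltimes_\red L(A) \rightarrow H \ltimes_\red A$ is a $KK$-equivalence.
\end{theorem}

\proof We show that $H \ltimes_\red A \in \bra H_0 \ltimes A \ket$ in $KK$ for every $H$-$C^*$-algebra $A$. Applied to the cone of a cellular approximation, this proves the theorem.

Let $H = B_q$. For a $K_q \times T$-$C^*$-algebra $Y$, let $\theta'$ be the action of the diagonal copy of $T$. It satisfies $\alpha\, \theta'_t = (\kappa_t \otimes \theta'_t)\alpha$. Conjugation by $C_t$ induces $\kappa_t$ on $C(K_q)$ and $\Ad(t)$ on $C^*(K_q)$. Together with \eqref{borelaction}, this shows that $\Ad(C_t) \otimes \theta_t \otimes \theta'_t$ defines an action of $T$ on $A \boxtimes Y$ extending $\theta$ and $\theta'$. We obtain a functor
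$$
KK^{K_q \times T} \rightarrow KK, \qquad Y \mapsto T \ltimes (A \boxtimes Y),
$$
which sends $\C$ to $T \ltimes A$.

For $Y = C(K_q)$ we have $\theta' = \kappa$. The coproduct is given by conjugating $f \otimes 1$ with the right regular corepresentation, whose first leg commutes with $C^*(K_q)$. Undoing this conjugation gives a $T$-equivariant isomorphism
$$
A \boxtimes C(K_q) \cong [\hat{\alpha}(A)(C(K_q) \otimes 1)] = \hat{K}_q \ltimes_\red A.
$$
So the functor sends $C(K_q)$ to $B_q \ltimes_\red A$, and Corollary \ref{regular} yields the claim. For $H = \hat{K}_q$ the same argument applies with $T$ omitted. \qed

\begin{prop} \label{gammaone}
We have $\gamma = 1$ if and only if $G$ is a product of copies of $SL(2,\C)$.
\end{prop}

\proof For $G = SL(2,\C)$ it is shown in \cite[section 4]{Voigtfo} that $\C$ is a retract of $Z$ in $KK^{G_q}$. Taking tensor products, the same holds for products of copies of $SL(2,\C)$. Proposition \ref{cellular} then gives $\C \in \bra \CI \ket$. Thus $\DD$ is invertible and $\gamma = 1$.

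Now suppose that $G$ has a simple factor $G'$ of rank at least two, and let $Z' \subset Z$ be the corresponding flag manifold. By Arano's theorem \cite{Arano}, $G'_q$ has property (T). So its full group $C^*$-algebra contains a projection $z$ which acts in every unitary representation as the projection onto the invariant vectors. Consider a $G'_q$-equivariant Kasparov module from $\C$ to $\C$ or to $C[0,1]$, on which we may assume that $\C$ acts unitally. By almost invariance, its operator $F$ commutes with the group $C^*$-algebra modulo compact operators. Hence the index of $zFz$ defines a homomorphism $KK^{G'_q}(\C,\C) \rightarrow \mathbb{Z}$, and this sends $1$ to $1$.

We claim that it sends the restriction of $\gamma$ to $0$. Since $\gamma$ factors through $\iota$, it is represented on a Hilbert space with a unital covariant representation of $Z'$. An invariant unit vector would give a $G'_q$-invariant state on $Z'$, so it suffices to show that there is no such state.

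Invariance under the compact subgroup forces such a state to be $h$. Invariance under the discrete subgroup then says that
$$
(h \otimes \id)(u^\lambda (f \otimes 1) (u^\lambda)^*) = h(f) 1
$$
for all $f \in Z'$ and all dominant weights $\lambda$ of $G'$. For $f \geq 0$, comparison with \eqref{deftau} gives $c_\lambda \tau_\lambda(f) \leq h(f)1$. By Proposition \ref{toeplitz} a) we obtain $c\, \epsilon \leq h$ on $Z'$. Applying this in the second leg of $\Delta(f)$ yields $c f \leq h(f)1$ for all positive $f \in Z'$. But $Z'$ is infinite dimensional, so it contains more than $1/c$ pairwise orthogonal positive elements of norm one. Their sum has norm one and Haar state larger than $1$, a contradiction. \qed

We can now state and prove our main result.

\begin{theorem} \label{main}
Let $G_q$ be a complex semisimple quantum group and let $A$ be a separable $G_q$-$C^*$-algebra.
\begin{itemize}
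\item[a)] The assembly map $\mu_q^A$ is split injective, naturally in $A$. Its image is the range of the idempotent induced by $\id_A \boxtimes \gamma$, and
$$
K_*(G_q \ltimes_\red A) = \operatorname{im}(\mu_q^A) \oplus \ker(\iota_*),
$$
where $\iota_*: K_*(G_q \ltimes_\red A) \rightarrow K_*(G_q \ltimes_\red (A \boxtimes C(K_q/T)))$ is induced by $\id_A \boxtimes \iota$.
\item[b)] The map $\mu_q^A$ is bijective if $A$ lies in the localising subcategory generated by the trivial actions and all actions induced from $K_q$ or from $B_q$.
\item[c)] The strong Baum-Connes property $KK^{G_q} = \bra \CI \ket$ holds if and only if $G$ is a product of copies of $SL(2,\C)$. In this case $\mu_q^A$ is bijective for all $A$.
\end{itemize}
\end{theorem}

\proof a) By Lemma \ref{ideal}, $\mu_q^A$ is induced by $\id_A \boxtimes \DD$. By Theorem \ref{dualdirac}, $\id_A \boxtimes \eta$ induces a natural left inverse $\eta_*$. Hence the image of $\mu_q^A$ is the range of the idempotent induced by $\gamma_A = \id_A \boxtimes \gamma$, with complement $\ker(\eta_*)$. Since $\eta$ factors through $\iota$, we have $\ker(\iota_*) \subset \ker(\eta_*)$.

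For the other inclusion let $N \in \CC$ and $P \in \bra \CI \ket$. Lemma \ref{ideal} shows that $N \boxtimes \PP \cong 0$ and that $\id_P \boxtimes \DD$ is invertible. Thus $\gamma_N = 0$ and $\gamma_P = \id$. Every morphism $g: N \rightarrow P$ therefore satisfies $g = \gamma_P\, g = g\, \gamma_N = 0$. Now $(1 - \gamma)\DD = 0$, so $1 - \gamma$ factors through the cone of $\DD$, which lies in $\CC$. Since $Z \in \bra \CI \ket$, we get $\iota(1 - \gamma) = 0$. So $\iota = \iota \DD \eta$, and $\ker(\eta_*) \subset \ker(\iota_*)$.

b) The objects for which $\mu_q^A$ is bijective form a localising subcategory containing $\CI$. By a) it suffices to prove surjectivity for the two other kinds of generators.

Let $A = \ind_{B_q}^{G_q}(A')$ be induced in the sense of Vaes, and let $L(A') \rightarrow A'$ be a cellular approximation in $KK^{B_q}$. Induction in stages \cite[section 2]{NV} gives
$$
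\ind_{B_q}^{G_q} \ind_T^{B_q} \cong \ind_{K_q}^{G_q} \ind_T^{K_q},
$$
so that $\ind_{B_q}^{G_q}(L(A')) \in \bra \CI \ket$. The morphism $\ind_{B_q}^{G_q}(L(A')) \rightarrow A$ thus factors through $L(A)$. By the imprimitivity theorem \cite{Vaes}, the functors $G_q \ltimes_\red \ind_{B_q}^{G_q}(-)$ and $B_q \ltimes_\red -$ are naturally Morita equivalent. So this morphism induces an isomorphism on $K_*(G_q \ltimes_\red -)$ by Theorem \ref{borel}. It follows that $\mu_q^A$ is surjective.

For trivial actions we use the bijectivity of $\mu_q^\C$ from \cite[Theorem 5.7]{Voigt}. The algebra $C^*_\red(G_q)$ is of type I, see \cite{MV}, \cite{VYbook}. The algebra $G_q \ltimes_\red \PP$ is in the bootstrap class as well. Indeed, $\PP \in \bra \ind_{K_q}^{G_q}(Z) \ket$ by Proposition \ref{cellular} and Theorem \ref{dualdirac}, and $K_q \ltimes Z$ is Morita equivalent to $C^*(T)$. Hence $G_q \ltimes_\red \DD$ is a $KK$-equivalence. If the action on $A$ is trivial, then $\mu_q^A$ is induced by the tensor product of this equivalence with $A$.

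c) If $\gamma = 1$ then $A \cong A \boxtimes \PP \in \bra \CI \ket$ for all $A$. Conversely, if $\C \in \bra \CI \ket$ then $\DD$ is invertible and $\gamma = 1$. Now apply Proposition \ref{gammaone}. \qed

In higher rank, Theorem \ref{main} reduces the Baum-Connes conjecture with coefficients for $G_q$ to the injectivity of $\iota_*$. We have not proved this injectivity for general $A$, and part c) shows that it cannot come from a left inverse of $\iota$ in $KK^{G_q}$.

Let us finally note that Theorem \ref{dualdirac} extends the equivariant Poincar\'e duality of \cite{NV} and \cite{VYflag} to all full quantum flag manifolds. The functor $\PP \boxtimes -$ is the range of the natural idempotent $\gamma \boxtimes \id$, so it is adjoint to itself. Taking $m$ copies, we obtain natural isomorphisms
$$
KK^{G_q}_*(C(K_q/T) \boxtimes A, A') \cong KK^{G_q}_*(A, C(K_q/T) \boxtimes A')
$$
for all $G_q$-$C^*$-algebras $A$ and $A'$.

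\begin{thebibliography}{99}

\bibitem{Arano} Y. Arano, Comparison of unitary duals of Drinfeld doubles and complex semisimple Lie groups, \emph{Comm. Math. Phys.} 351 (2017), 1137--1147.

\bibitem{BS} S. Baaj and G. Skandalis, $C^*$-alg\`ebres de Hopf et th\'eorie de Kasparov \'equivariante, \emph{$K$-Theory} 2 (1989), 683--721.

\bibitem{BCH} P. Baum, A. Connes and N. Higson, Classifying space for proper actions and $K$-theory of group $C^*$-algebras, \emph{Contemp. Math.} 167 (1994), 240--291.

\bibitem{BGN} S. Bhattacharjee, O. Giselsson and S. Neshveyev, Cartan subproduct systems, arXiv:2512.17690.

\bibitem{CH} A. Connes and N. Higson, D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 311 (1990), 101--106.

\bibitem{Jantzen} J. C. Jantzen, \emph{Lectures on quantum groups}, Graduate Studies in Mathematics 6, Amer. Math. Soc., 1996.

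\bibitem{Kashiwara} M. Kashiwara, On crystal bases of the $q$-analogue of universal enveloping algebras, \emph{Duke Math. J.} 63 (1991), 465--516.

\bibitem{Kasparov} G. Kasparov, Equivariant $KK$-theory and the Novikov conjecture, \emph{Invent. Math.} 91 (1988), 147--201.

\bibitem{KL} D. Kazhdan and G. Lusztig, Proof of the Deligne-Langlands conjecture for Hecke algebras, \emph{Invent. Math.} 87 (1987), 153--215.

\bibitem{Kitamura} K. Kitamura, Partial Pontryagin duality for actions of quantum groups on $C^*$-algebras, arXiv:2210.12838.

\bibitem{Meyer} R. Meyer, Homological algebra in bivariant $K$-theory and other triangulated categories. II, \emph{Tbil. Math. J.} 1 (2008), 165--210.

\bibitem{MNtriangulated} R. Meyer and R. Nest, The Baum-Connes conjecture via localisation of categories, \emph{Topology} 45 (2006), 209--259.

\bibitem{MNcompact} R. Meyer and R. Nest, An analogue of the Baum-Connes isomorphism for coactions of compact groups, \emph{Math. Scand.} 100 (2007), 301--316.

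\bibitem{MRW} R. Meyer, S. Roy and S. L. Woronowicz, Quantum group-twisted tensor products of $C^*$-algebras, \emph{Internat. J. Math.} 25 (2014), 1450019.

\bibitem{MV} A. Monk and C. Voigt, Complex quantum groups and a deformation of the Baum-Connes assembly map, \emph{Trans. Amer. Math. Soc.} 371 (2019), 8849--8877.

\bibitem{NTdirac} S. Neshveyev and L. Tuset, The Dirac operator on compact quantum groups, \emph{J. Reine Angew. Math.} 641 (2010), 1--20.

\bibitem{NThom} S. Neshveyev and L. Tuset, Quantized algebras of functions on homogeneous spaces with Poisson stabilizers, \emph{Comm. Math. Phys.} 312 (2012), 223--250.

\bibitem{NV} R. Nest and C. Voigt, Equivariant Poincar\'e duality for quantum group actions, \emph{J. Funct. Anal.} 258 (2010), 1466--1503.

\bibitem{Rieffel} M. A. Rieffel, Matrix algebras converge to the sphere for quantum Gromov-Hausdorff distance, \emph{Mem. Amer. Math. Soc.} 168 (2004), no. 796, 67--91.

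\bibitem{Steinberg} R. Steinberg, On a theorem of Pittie, \emph{Topology} 14 (1975), 173--177.

\bibitem{SD} J. V. Stokman and M. S. Dijkhuizen, Quantized flag manifolds and irreducible $*$-representations, \emph{Comm. Math. Phys.} 203 (1999), 297--324.

\bibitem{Vaes} S. Vaes, A new approach to induction and imprimitivity results, \emph{J. Funct. Anal.} 229 (2005), 317--374.

\bibitem{VV} S. Vaes and R. Vergnioux, The boundary of universal discrete quantum groups, exactness, and factoriality, \emph{Duke Math. J.} 140 (2007), 35--84.

\bibitem{Voigtfo} C. Voigt, The Baum-Connes conjecture for free orthogonal quantum groups, \emph{Adv. Math.} 227 (2011), 1873--1913.

\bibitem{Voigt} C. Voigt, On the assembly map for complex semisimple quantum groups, arXiv:1912.08646.

\bibitem{VYflag} C. Voigt and R. Yuncken, Equivariant Fredholm modules for the full quantum flag manifold of $SU_q(3)$, \emph{Doc. Math.} 20 (2015), 433--490.

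\bibitem{VYbook} C. Voigt and R. Yuncken, \emph{Complex semisimple quantum groups and representation theory}, Lecture Notes in Mathematics 2264, Springer, 2020.

\bibitem{Yamashita} M. Yamashita, Equivariant comparison of quantum homogeneous spaces, \emph{Comm. Math. Phys.} 317 (2013), 593--614.

\end{thebibliography}

\end{document}
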